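\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\counterwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\Ha}{\mathbb H}\newcommand{\X}{\mathbb X}\newcommand{\sph}{\mathbb S}\newcommand{\RP}{\mathbb{RP}}
\newcommand{\F}{\mathcal F}\newcommand{\U}{\mathcal U}\newcommand{\g}{\mathfrak g}
\newcommand{\SO}{\mathrm{SO}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ein}{\mathrm{Ein}}\newcommand{\Iso}{\mathrm{Iso}}\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Ad}{\mathrm{Ad}}\newcommand{\Th}{\mathrm{Th}}\newcommand{\codim}{\operatorname{codim}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
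\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{On the Fibration Problem for Anosov Surface Group Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a closed surface of genus $g\geq 2$. An Anosov representation $\rho:\pi_1S\to G$ and a balanced ideal determine a closed manifold $M_\rho$, which is known to fiber over $S$ when $\rho$ is a deformation of a representation factoring through $\SL(2,\R)$. We give a combinatorial condition on the ideal under which no assumption on $\rho$ is needed: $M_\rho$ is a smooth fiber bundle over $S$ if $G$ is complex, and is virtually one if the flag manifold has finite fundamental group. For $p$-Anosov representations into $\SO_0(p,p+1)$ with $p\geq4$, the condition holds for all but $\lceil p/2\rceil$ balanced ideals. In the opposite direction, we construct for every nontrivial knot a $3$-Anosov representation into $\SO_0(3,4)$ whose $\Ein^{2,3}$-manifold contains the knot group in its fundamental group and does not fiber over $S$. Finally, in rank at least two and dimension at least five, the locally symmetric space of every Anosov surface group is a vector bundle over $S$.
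\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Labourie introduced Anosov representations in order to understand the Hitchin component \cite{Lab06}, and Guichard--Wienhard extended the notion to all hyperbolic groups $\Gamma$ and semisimple Lie groups $G$ \cite{GW12}. These representations give rise to geometric structures. By work of Guichard--Wienhard and Kapovich--Leeb--Porti \cite{GW12,KLP18}, a \emph{balanced ideal} $I$ in the Weyl group specifies a way to thicken the limit set of $\rho$ to a compact subset $\Lambda_\rho$ of a flag manifold $\F$. The group acts properly and cocompactly on $\Omega_\rho=\F\setminus\Lambda_\rho$. If $\Gamma$ is torsion-free, the quotient $M_\rho$ is a closed $(G,\F)$-manifold.

Suppose $\Gamma=\pi_1S$, where $S$ is a closed oriented surface of genus at least two. The covering $\Omega_\rho\to M_\rho$ is classified by a map $M_\rho\to S$. We say that $M_\rho$ \emph{fibers} if this map is homotopic to a smooth fiber bundle projection. We say it \emph{virtually fibers} if the same is true of a lift $M'\to S'$ to finite covers. Alessandrini--Maloni--Tholozan--Wienhard proved that $M_\rho$ fibers whenever $\rho$ can be deformed, through Anosov representations, to an \emph{$\iota$-Fuchsian} representation, meaning a Fuchsian representation followed by a homomorphism $\iota:\SL(2,\R)\to G$ \cite{AMTW25}. Under this hypothesis, Davalo--Evans studied $G=\SO_0(p,p+1)$ acting on the Einstein universe $\Ein^{p-1,p}$. They showed that the fiber is a sphere bundle over $\RP^{p-1}$ and described the global topology \cite{DE25}.

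That hypothesis reaches only some components of the space of Anosov representations, and it cannot simply be dropped. Gromov--Lawson--Thurston found convex cocompact surface groups in $\SO_0(4,1)$ whose limit sets are wild knots, and for these $M_\rho$ does not fiber \cite{GLT88}. In view of such examples, the authors of \cite{AMTW25} suggest that no systematic description of $M_\rho$ is possible in general. We address the following questions.
\begin{enumerate}[noitemsep,label=(\roman*)]
\item For which ideals does $M_\rho$ fiber for \emph{every} Anosov representation?
\item Do the Einstein manifolds of \cite{DE25} fiber for every $p$-Anosov representation?
\item Is the locally symmetric space of an arbitrary Anosov surface group a bundle over $S$?
\end{enumerate}

\subsection{Main Results}

\subsubsection{The fibration theorem}
A relative position $w$ is \emph{slim} if $w_0w\not\leq w$ in the Bruhat order. Every element of a balanced ideal is slim. We call a slim position $w$ \emph{extremal} if there is no simple reflection $s$ such that $ws>w$ and $ws$ is still slim. An ideal is \emph{non-extremal} if it contains no extremal position. We write $\codim I$ for the real codimension of the thickening of a point. Details are in Section \ref{Sec:Prelim}.

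\begin{theorem}[Unknotting]\label{Thm:Unknot}
Let $\rho:\Gamma\to G$ be an Anosov representation of a hyperbolic group, and let $I$ be a non-extremal balanced ideal with $\codim I\geq\dim\partial\Gamma+3$. Then $\Omega_\rho$ is connected and $\pi_1\Omega_\rho\to\pi_1\F$ is an isomorphism.
\end{theorem}

Here $\dim\partial\Gamma$ is the topological dimension. Nothing is assumed about the regularity or the Hausdorff dimension of the limit set.

\begin{theorem}[Fibration]\label{Thm:Fibration}
Let $I$ be a non-extremal balanced ideal with $\codim I\geq4$, and suppose $\dim\F\geq7$. Let $\rho:\pi_1S\to G$ be any Anosov representation of the corresponding type.
\begin{enumerate}[noitemsep,label=(\roman*)]
\item If $\F$ is simply connected, for instance if $G$ is complex, then $M_\rho$ fibers, with simply connected fiber.
\item If $\pi_1\F$ is finite, then $M_\rho$ virtually fibers.
\end{enumerate}
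\end{theorem}

For $p$-Anosov representations, the excluded ideals can be listed. Write $\Iso_j$ for the space of isotropic $j$-planes. For $2a-1\leq p$, let $I_a$ be the balanced ideal that thickens $T\in\Iso_p$ to
\[\{L\in\Iso_{2a-1}\mid \dim(L\cap T)\geq a\}.\]
The ideal $I_1$ gives the domain in the Einstein universe.

\begin{corollary}\label{Cor:TypeB}
Let $p\geq4$, and let $I$ be a balanced ideal for $p$-Anosov representations other than $I_1,\dots,I_{\lceil p/2\rceil}$. Then $M_\rho$ fibers for every $p$-Anosov $\rho:\pi_1S\to\SO(2p+1,\C)$, and it virtually fibers for every $p$-Anosov $\rho:\pi_1S\to\SO_0(p,p+1)$.
\end{corollary}

For comparison, the Tits metric thickenings alone correspond to the chambers cut out of the Weyl chamber by the hyperplanes $\sum\pm a_i=0$. There are $3,7,21,135,2470$ of these for $p=4,\dots,8$ \cite{HR04}. Theorem \ref{Thm:Fibration} also applies to the \emph{lower half} ideals of \cite{DS20}, namely the balanced ideals all of whose elements have at most half the length of $w_0$.

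\begin{corollary}\label{Cor:TypeA}
Let $d\geq10$ and let $I$ be a lower half ideal. Then $M_\rho$ fibers for every Borel Anosov $\rho:\pi_1S\to\SL(d,\C)$, and it virtually fibers for every Borel Anosov $\rho:\pi_1S\to\SL(d,\R)$.
\end{corollary}

\subsubsection{Knotted Einstein structures}
Question (ii) has a negative answer for $p=3$.

\begin{theorem}[Knotted Einstein Structures]\label{Thm:Knot}
For every nontrivial smooth knot $\kappa\subset\sph^3$ there are a closed surface $S$ and a $3$-Anosov representation $\rho:\pi_1S\to\SO_0(3,4)$ whose $\Ein^{2,3}$-manifold $M_\rho$ has the following properties.
\begin{enumerate}[noitemsep,label=(\roman*)]
\item The knot group $\pi_1(\sph^3\setminus\kappa)$ embeds in $\pi_1M_\rho$.
\item There is no fiber bundle projection $M_\rho\to S$, and $M_\rho$ does not virtually fiber.
\end{enumerate}
\end{theorem}

We deduce this from an approximation theorem valid for all $p$. A tangent vector at $T\in\Iso_p(\R^{p,p+1})$ is a linear map $\phi:T\to\R^{p,p+1}/T$ for which the form $\langle\phi\,\cdot,\cdot\rangle$ on $T$ is skew. We call $\phi$ \emph{generic} if it is injective and this form has the largest possible rank, $2\lfloor p/2\rfloor$.

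\begin{theorem}[Approximation]\label{Thm:Approx}
Let $p\geq3$, and let $\xi:\sph^1\to\Iso_p(\R^{p,p+1})$ be a smooth transverse curve with everywhere generic velocity. Then there are closed surfaces $S_N$, identifications $\partial\pi_1S_N\cong\sph^1$, and $p$-Anosov representations $\rho_N:\pi_1S_N\to\SO_0(p,p+1)$ whose limit maps converge uniformly to $\xi$.
\end{theorem}

\subsubsection{Locally symmetric spaces}
Let $\X$ be the symmetric space of $G$. In higher rank, the quotient of $\X$ never detects knotting, even for the representations of Theorem \ref{Thm:Knot}.

\begin{theorem}[Vector Bundle Structure]\label{Thm:LocSym}
Suppose $G$ has real rank at least two. Let $B$ be a closed aspherical smooth manifold with $4\leq2\dim B<\dim\X$, and let $\rho:\pi_1B\to G$ be Anosov. Then $\rho(\pi_1B)\backslash\X$ is diffeomorphic to a vector bundle over $B$. This bundle depends only on the connected component of $\rho$ in $\mathrm{Hom}(\pi_1B,G)$.
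\end{theorem}

Thus, for a surface group and $\dim\X\geq5$, the quotient is either $S\times\R^{\dim\X-2}$ or the nontrivial oriented bundle of the same rank. The examples of \cite{GLT88} show that this conclusion fails for $\X=\Ha^4$.

\subsection{Related Work and Further Remarks}
The closest earlier result is the fibration theorem of \cite{AMTW25}, which proved a conjecture of Dumas--Sanders \cite{DS20}. Fibers for $\iota$-Fuchsian representations are described in \cite{ADL24,Dav25,DE25,Har26}. For maximal representations into $\SO_0(2,n+1)$, Collier--Tholozan--Toulisse obtain a fibration from maximal surfaces \cite{CTT19}. All of these arguments use a geometric model for the representation, and no such model is available for a general Anosov representation. Kassel--Nolte \cite{KN26} do treat all Anosov surface groups, but they study the characteristic class of $\rho$ rather than the manifold $M_\rho$. Anosov locally symmetric spaces were known to be interiors of compact manifolds \cite{GKW15,KL18}. Theorem \ref{Thm:LocSym} identifies them.

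Several of our tools are classical. The flattening of a graph in Lemma \ref{Lem:Klee} is Klee's trick \cite{Kle55}, which is standard in taming theory \cite{DV09}. The use of pseudoisotopy in fibering problems goes back to Casson \cite{Cas67}. The computation of the end of a product in Section \ref{Sec:LocSym} follows Stallings \cite{Sta62}. Theorem \ref{Thm:Approx} is modeled on the necklaces of \cite{GLT88}, but it needs a different construction, since the inclusion $\SO_0(1,4)<\SO_0(3,4)$ does not make those groups $3$-Anosov. The transverse $3$-sphere in which we place the knots was found by Evans--Riestenberg \cite{ER25}.

\begin{remark}
We do not settle question (i) for ideals of codimension at least four that contain an extremal position. These include the Einstein universe for $p\geq4$ and the projective spaces of \cite{ADL24} in high dimension. In Theorem \ref{Thm:Knot}, the ideal contains an extremal position and has codimension three.
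\end{remark}

\section{Preliminaries}\label{Sec:Prelim}

\subsection{Anosov Representations and Their Domains}
Throughout, $G$ is a connected semisimple linear Lie group with maximal compact subgroup $K$. We write $\mu:G\to\overline{\mathfrak a}^+$ for the Cartan projection, $\Delta$ for the simple restricted roots, and $W$ for the Weyl group, with longest element $w_0$. Fix a nonempty $\Theta\subset\Delta$ invariant under the opposition involution, and let $\F_\Theta$ be the corresponding flag manifold.

A representation $\rho:\Gamma\to G$ is \emph{$\Theta$-Anosov} if $\alpha(\mu(\rho(\gamma)))$ grows at least linearly in the word length of $\gamma$ for each $\alpha\in\Theta$ \cite{KLP17,BPS19}. It then has a continuous equivariant limit map $\xi_\rho:\partial\Gamma\to\F_\Theta$. This map is \emph{transverse}: distinct points have transverse images.

For $G=\SO_0(p,p+1)$ and $\F_\Theta=\Iso_p$, we say \emph{$p$-Anosov}. The condition is then that the singular value ratio $\sigma_{p+1}/\sigma_p$ of $\rho(\gamma)$ decays exponentially. Two points $T,T'\in\Iso_p$ are transverse when $T\cap T'^\perp=0$. If $\gamma_n\to y\in\partial\Gamma$, a subsequence of $\rho(\gamma_n)$ converges to the constant $\xi_\rho(y)$, locally uniformly on a dense open subset of $\Gr_p(\R^{2p+1})$.

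We recall the construction of \cite{KLP18}. Let $\F_\Delta$ be the full flag manifold, and let $W_\Theta$ be generated by the reflections in $\Delta\setminus\Theta$. The position of a full flag relative to $x\in\F_\Theta$ is a coset $w\in W_\Theta\backslash W$. The flags in position $w$ form a submanifold $C_w(x)$, and we put $X_w(x)=\bigcup_{v\leq w}C_v(x)$. The map $w\mapsto w_0w$ is an order-reversing involution of $W_\Theta\backslash W$. A position $w$ is \emph{slim} if $w_0w\not\leq w$, and in that case
\begin{equation}\label{Eq:Slim}
X_w(x)\cap X_w(y)=\emptyset\quad\text{for all transverse }x,y\in\F_\Theta .
\end{equation}
An ideal $I\subset W_\Theta\backslash W$ is \emph{balanced} if it contains exactly one of $w$ and $w_0w$ for each $w$. Its elements are then slim, and the thickenings $\Th(x)=\bigcup_{w\in I}C_w(x)$ of transverse points are disjoint. If $\Th(x)$ is a union of fibers of a projection $\F_\Delta\to\F$ to a flag manifold, we may regard it as a subset of $\F$. The choice $\F=\F_\Delta$ is always allowed. We set
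\[\Lambda_\rho=\bigcup_{y\in\partial\Gamma}\Th(\xi_\rho(y)),\qquad\Omega_\rho=\F\setminus\Lambda_\rho,\qquad M_\rho=\rho(\Gamma)\backslash\Omega_\rho .\]
The action on $\Omega_\rho$ is properly discontinuous and cocompact \cite{GW12,KLP18}.

\subsection{Extremal Positions}
A simple reflection $s$ is an \emph{ascent} of $w$ if $ws>w$ in $W_\Theta\backslash W$. Let $\pi_s$ be the projection of $\F_\Delta$ whose fibers are the panels of type $s$. These fibers are spheres of positive dimension. The gate property of spherical buildings gives the following: if $s$ is an ascent of $w$, then
\begin{equation}\label{Eq:Gate}
\text{a fiber of $\pi_s$ that meets $C_w(x)$ meets it in one point and lies in $X_{ws}(x)$.}
\end{equation}

\begin{definition}[Extremal Position]
A slim position $w$ is \textbf{extremal} if $ws$ fails to be slim for every ascent $s$ of $w$.
\end{definition}

\begin{proposition}[Extremal Positions in Type $B$]\label{Prop:TypeB}
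Let $G$ be $\SO_0(p,p+1)$ or $\SO(2p+1,\C)$, with $\F_\Theta=\Iso_p$. The balanced ideals containing an extremal position are exactly $I_1,\dots,I_{\lceil p/2\rceil}$. Every balanced ideal has codimension at least $p$.
\end{proposition}

\begin{proof}
The position of an isotropic flag $(L_j)$ relative to $T$ is the subset $w\subset\{1,\dots,p\}$ for which $w(j):=|w\cap[1,j]|$ equals $\dim(L_j\cap T)$. We have $v\leq w$ if and only if $v(j)\geq w(j)$ for all $j$, and $w_0w$ is the complement of $w$. Hence $w$ is slim if and only if $w(j)>j/2$ for some $j$. The reflection $s_j$ is an ascent when $j\in w$ and $j+1\notin w$. It lowers $w(j)$ by one and leaves the other values unchanged.

If a slim position has two ascents, one of them preserves a given inequality $w(j)>j/2$. So an extremal position has a single ascent, and is an interval $[a,b]$. This interval is slim exactly when $b\geq2a-1$, and it stays slim after applying $s_b$ exactly when $b\geq2a$. The extremal positions are therefore the intervals $[a,2a-1]$. The ideal generated by $[a,2a-1]$ is $\{w\mid w(2a-1)\geq a\}=I_a$. It is balanced, so it is the only balanced ideal containing $[a,2a-1]$.

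Over the base field, $C_w$ has codimension $\sum_{i\in w}(p+1-i)$. If $w$ is slim, the least $j$ with $w(j)>j/2$ is odd, so $w$ lies in some $I_a$. Its codimension is then at least $ap-\frac32a(a-1)$. This is at least $p$, because $p\geq2a-1$.
\end{proof}

\begin{proposition}[Extremal Positions in Type $A$]\label{Prop:TypeA}
For $G=\SL(d,\R)$ or $\SL(d,\C)$ and $\Theta=\Delta$, an extremal position has codimension at most $d^2/8+d-1$ over the base field.
\end{proposition}

\begin{proof}
The position $w$ of a flag $(L_j)$ relative to $(V_i)$ is recorded by $r(i,j)=\dim(V_i\cap L_j)$. It is slim if and only if $r(i,j)+r(d-i,j)>j$ for some $i,j$. An ascent $s_k$ changes only the numbers $r(\cdot,k)$, and lowers each by at most one.

Let $w$ be extremal, and fix $j$ as above. Then $s_j$ is the only ascent of $w$, and $r(i,j)+r(d-i,j)\leq j+2$ for all $i$. Thus $X_w$ is the preimage of a Schubert variety in the Grassmannian of $j$-planes, of codimension
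\[\sum_{i=1}^{d-1}r(i,j)-\binom j2\leq\frac{(d-1)(j+2)}2-\binom j2=\frac{j(d-j)}2+d-1.\qedhere\]
\end{proof}

A lower half ideal has codimension at least $d(d-1)/4$ over the base field, which exceeds this bound when $d\geq10$. The real groups in Corollaries \ref{Cor:TypeB} and \ref{Cor:TypeA} have $K$ semisimple, so their flag manifolds have finite fundamental group. Both corollaries therefore follow from Theorem \ref{Thm:Fibration}.

\subsection{Results from High-Dimensional Topology}\label{Sec:Tools}
Besides the simply connected $h$-cobordism theorem, we use the following results. All manifolds are smooth.
\begin{enumerate}[label=(T\arabic*)]
\item\label{T:PD} \cite{Got79}. In a fibration of spaces homotopy equivalent to finite complexes, the total space satisfies Poincar\'e duality if and only if the base and the fiber do.
\item\label{T:Cappell} \cite[Theorem 1 and its relative form]{Cap76}. Let $f:(V,\partial V)\to(Y,\partial Y)$ be a homotopy equivalence from a compact manifold of dimension at least six to a Poincar\'e pair. Let $(Z,\partial Z)$ be a connected two-sided Poincar\'e subpair of codimension one, along which $f|_{\partial V}$ is already split. Suppose $\pi_1Z$ injects in $\pi_1Y$ and contains every element whose square it contains. Suppose also $\mathrm{Wh}(\pi_1Y)=0=\widetilde K_0(\Z\pi_1Z)$. Then $f$ is homotopic rel boundary to a map \emph{split} along $Z$. This means that it is transverse to $Z$ and restricts to homotopy equivalences over $Z$ and over its complement.
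\item\label{T:BL} \cite{BL66}. Let $V$ be a closed manifold of dimension at least six whose universal cover has finitely generated homology. Any map $V\to\sph^1$ inducing an isomorphism on $\pi_1$ is homotopic to a fiber bundle projection.
\item\label{T:Cerf} \cite{Cer70}. Let $F$ be closed and simply connected, with $\dim F\geq5$. The space of functions $F\times[0,1]\to[0,1]$ that have no critical points and equal the projection near the boundary is path connected.
\item\label{T:Sieb} \cite{Sie69}. Let $V$ be a connected manifold of dimension at least five with compact boundary, such that $\partial V\hookrightarrow V$ is a homotopy equivalence. Suppose $V$ has one end, and the inverse system of fundamental groups of its neighborhoods is pro-isomorphic to $\pi_1V$ by inclusion. Then $V$ is diffeomorphic to $\partial V\times[0,\infty)$.
\end{enumerate}
The groups $\mathrm{Wh}$ and $\widetilde K_0$ vanish for free groups and for surface groups \cite{Wal78}.

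\section{The Fibration Theorem}

The proof has two steps. First we show that each stratum of $\Lambda_\rho$ is a graph over a flag manifold of smaller dimension, so that discs can be pushed off it. Then we build the fibration by cutting $S$ down to a disc.

\subsection{Pushing Discs off the Limit Set}
Let $V$ be a closed connected $n$-manifold. Call $Z\subset V$ \emph{negligible} if, for every finite complex $L$ of dimension at most two, the maps $L\to V$ that miss $Z$ are dense in the uniform topology. For compact $Z$ these maps form an open set. By Baire's theorem, a countable union of compact negligible sets is negligible. If $Z$ is compact and negligible, then perturbing paths, loops and discs shows that $V\setminus Z$ is connected and that $\pi_1(V\setminus Z)\to\pi_1V$ is an isomorphism.

\begin{lemma}[Graphs are Negligible]\label{Lem:Klee}
Let $\pi:V\to V'$ be a submersion with fibers of positive dimension. If $Z\subset V$ is compact, $\dim Z\leq n-3$, and $\pi|_Z$ is injective, then $Z$ is negligible.
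\end{lemma}

\begin{proof}
After cutting $Z$ into finitely many compact pieces, we may assume it lies in a chart $\R^{n-1}\times\R$ in which $\pi$ is independent of the last coordinate. Then $Z$ is the graph of a continuous function on a compact set $Z_0\subset\R^{n-1}$. Extend this function to $\varphi:\R^{n-1}\to\R$. Composing with $(z,t)\mapsto(z,t-\varphi(z))$ gives a topological chart in which $Z=Z_0\times\{0\}$.

Let $f:L\to V$ be a map. After subdividing, choose a subcomplex $L'$ that is a neighborhood of $f^{-1}(Z)$ and is mapped into this chart. It suffices to approximate $f|_{L'}=(f_1,f_2)$, since a small perturbation can be damped out near the frontier of $L'$, where $f$ stays away from $Z$. Approximate $f_2$ by a piecewise linear function that is nonzero at the vertices. Its zero set $L_0$ is a finite graph. The set $Z_0$ has dimension at most $(n-1)-2$, so it is nowhere dense and separates no connected open subset of $\R^{n-1}$ \cite[Chapter IV]{HW41}. Hence $f_1|_{L_0}$ can be approximated by a map missing $Z_0$. Extend this small correction of $f_1$ over $L'$. The resulting map misses $Z$.
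\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Unknot}]
Suppose first that $\F=\F_\Delta$, and let $n=\dim\F$. For $w\in I$, put
\[E_w=\{(y,f)\in\partial\Gamma\times\F\mid f\in C_w(\xi_\rho(y))\}.\]
This is a locally trivial bundle over $\partial\Gamma$ whose fiber is a manifold of dimension at most $n-\codim I$. It is therefore a countable union of compact sets of dimension at most $n-3$. The images of the spaces $E_w$ in $\F$ cover $\Lambda_\rho$.

Since $w$ is not extremal, it has an ascent $s$ with $ws$ slim. We claim that $(y,f)\mapsto\pi_s(f)$ is injective on $E_w$. Suppose $(y,f)$ and $(y',f')$ have the same image. By \eqref{Eq:Gate}, the fiber of $\pi_s$ through $f$ and $f'$ lies in both $X_{ws}(\xi_\rho(y))$ and $X_{ws}(\xi_\rho(y'))$. By \eqref{Eq:Slim} we get $y=y'$, and then $f=f'$ by \eqref{Eq:Gate}.

Each compact subset of $E_w$ thus embeds in $\F$, and its image is negligible by Lemma \ref{Lem:Klee}. So the compact set $\Lambda_\rho$ is negligible, which proves the theorem in $\F_\Delta$.

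In general, $\F_\Delta\to\F$ is a bundle with connected fiber, and it restricts to a bundle between the two domains. Dividing the isomorphic fundamental groups upstairs by the image of $\pi_1$ of the fiber gives the result in $\F$.
\end{proof}

\subsection{Fibering over a Surface}

\begin{proposition}[Fibering Criterion]\label{Prop:Fibering}
Let $M$ be a closed connected $n$-manifold with $n\geq7$, and let $f:M\to S$ induce an isomorphism on $\pi_1$. If $H_*(\widetilde M;\Z)$ is finitely generated, then $f$ is homotopic to a smooth fiber bundle projection.
\end{proposition}

\begin{proof}
Factor $f$ as a homotopy equivalence $M\to E$ followed by a fibration $E\to S$. The fiber $\Phi\simeq\widetilde M$ is simply connected with finitely generated homology, so it has the homotopy type of a finite complex. By \ref{T:PD} it is a Poincar\'e complex of dimension $n-2$. The pullback $E_A$ of $E$ to a compact curve or surface $A$ therefore gives a Poincar\'e pair $(E_A,E_{\partial A})$. In what follows, homotopies of maps to $A$ are lifted to $E_A$, and all maps are taken to be products on collars.

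\textbf{Step 1: a closed curve.} Let $c\subset S$ be a nonseparating simple closed curve. The subgroup $\pi_1c$ is maximal cyclic in $\pi_1S$, so it contains every element whose square it contains. By \ref{T:Cappell}, we may assume that $M\to E$ is split along $E_c$. Then $f^{-1}(c)$ is a closed $(n-1)$-manifold with fundamental group $\Z$, whose universal cover is homotopy equivalent to $\Phi$. By \ref{T:BL}, we may assume that $f^{-1}(c)\to c$ is a fiber bundle. After cutting along $c$, it remains to prove the following.

\smallskip
\emph{Claim. Let $A$ be a compact connected oriented surface with nonempty boundary. Let $(V,\partial V)\to(E_A,E_{\partial A})$ be a homotopy equivalence from a compact $n$-manifold, covering a map $f:V\to A$ that is a smooth fiber bundle over $\partial A$. Then $f$ is homotopic rel boundary to a smooth fiber bundle projection.}
\smallskip

\textbf{Step 2: arcs.} If $A$ is not a disc, choose a nonseparating properly embedded arc $a$. By the five lemma, the fibers of $f$ over $\partial A$ map to $\Phi$ by homotopy equivalences. So the equivalence is already split along $E_{\partial a}$ on the boundary. The group $\pi_1E_a$ is trivial and $\pi_1E_A$ is free, so \ref{T:Cappell} splits the equivalence along $E_a$. Now $f^{-1}(a)$ is a simply connected $h$-cobordism of dimension $n-1\geq6$. It is a product, and we may assume that $f^{-1}(a)\to a$ is a fiber bundle. Cutting along $a$ reduces the claim to a surface of larger Euler characteristic.

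\textbf{Step 3: the disc.} Write $A=[0,1]^2$, introducing corners. Let $F$ be a fiber over $\partial A$. It is closed and simply connected, of dimension $n-2\geq5$. Trivialize $f$ over the union of the bottom, left and right sides. Then $V$ is a simply connected $h$-cobordism from its bottom face $F\times[0,1]$ to its top face, and it is a product along the sides. So there is a diffeomorphism $V\cong F\times[0,1]^2$ under which $f$ is the projection near those three sides.

On the top face, $f$ is a function $f_1:F\times[0,1]\to[0,1]$ without critical points. By \ref{T:Cerf}, there is a smooth path $(f_t)$ of such functions from the projection $f_0$ to $f_1$, constant near $t=0$ and $t=1$. The map $(z,u,t)\mapsto(f_t(z,u),t)$ is a submersion that agrees with $f$ on $\partial V$. It is homotopic to $f$ rel boundary because $A$ is contractible. This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Fibration}]
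Suppose $\pi_1\F$ is finite. Let $\widetilde\Omega$ and $\widetilde\Lambda$ be the preimages of $\Omega_\rho$ and $\Lambda_\rho$ in the closed simply connected manifold $\widetilde\F$. By Theorem \ref{Thm:Unknot}, $\widetilde\Omega$ is the universal cover of $M_\rho$.

The set $\Lambda_\rho$ is homeomorphic to a bundle over the circle $\partial\pi_1S$ whose fiber $\Th(x)$ is a compact semialgebraic set. Hence $\widetilde\Lambda$ has finitely generated \v Cech cohomology. By Alexander--Lefschetz duality, $H_*(\widetilde\F,\widetilde\Omega)$ is finitely generated, and so is $H_*(\widetilde\Omega)$. Part (i) now follows from Proposition \ref{Prop:Fibering}.

For (ii), consider the extension $1\to\pi_1\F\to\pi_1M_\rho\to\pi_1S\to1$. The centralizer of $\pi_1\F$ has finite index, and it is a central extension of a surface group by a finite abelian group $A$. The class of this central extension vanishes on any cover of degree $|A|$. So some finite index subgroup of $\pi_1M_\rho$ maps isomorphically onto $\pi_1S'$, for a finite cover $S'\to S$. Apply Proposition \ref{Prop:Fibering} to the corresponding map $M'\to S'$.
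\end{proof}

\section{Locally Symmetric Spaces}\label{Sec:LocSym}

We now prove Theorem \ref{Thm:LocSym}. A singular one-parameter subgroup takes over the role of the fibers of $\pi_s$. By a \emph{neighborhood of infinity} we mean the complement of a compact set.

\begin{lemma}[Ends in Codimension Two]\label{Lem:Ends}
Let $Y$ be a connected $d$-manifold without boundary, homotopy equivalent to a finite complex of dimension at most $d-2$. Then every neighborhood of infinity contains a connected one, $U$, with $\pi_1U\to\pi_1Y$ surjective.
\end{lemma}

\begin{proof}
Let $C\subset Y$ be a compact submanifold of codimension zero. Choose a larger one $D$ such that $C\hookrightarrow D$ factors up to homotopy through a complex of dimension at most $d-2$. The restriction $H^{d-1}(D)\to H^{d-1}(C)$ then vanishes for all local coefficients. By duality, so does
\[H_1(Y,Y\setminus D;\Z\pi_1Y)\to H_1(Y,Y\setminus C;\Z\pi_1Y).\]
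These groups are the reduced $H_0$ of the preimages of $Y\setminus D$ and $Y\setminus C$ in $\widetilde Y$. So the first preimage, which is nonempty, lies in a single component of the second. This component is invariant under $\pi_1Y$, and its image is the required $U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:LocSym}]
The group $\Gamma=\pi_1B$ is torsion-free, and we identify it with its discrete image in $G$. Put $V=\Gamma\backslash\X$ and $V'=\Gamma\backslash G$, so that $V'\to V$ is a principal $K$-bundle. The hypothesis gives $\dim\X\geq\dim B+3$.

\textbf{Step 1: $V'$ is a product.} Choose $\alpha\in\Theta$. Since the rank is at least two, there is a nonzero $v\in\overline{\mathfrak a}^+$ with $\alpha(v)=0$. For each $t\in\R$, either $\alpha$ or its image under the opposition involution vanishes on $\mu(\exp tv)$. Let $C\subset G$ be compact. If $\gamma C$ meets $C\exp(tv)$, then $\mu(\gamma)$ is within a bounded distance of $\mu(\exp tv)$. The Anosov condition leaves only finitely many such $\gamma$, and then $t$ is bounded.

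So $\Gamma\times\R$ acts properly and freely on $G$. It follows that $V'$ is a principal $\R$-bundle over a manifold $Y$, and hence $V'\cong Y\times\R$. The manifold $Y$ has dimension $\dim K+\dim\X-1$ and is homotopy equivalent to a $K$-bundle over $B$. Lemma \ref{Lem:Ends} therefore applies to $Y$.

\textbf{Step 2: the end of $V$.} For $U\subset Y$ as in Lemma \ref{Lem:Ends} and $T>0$, the sets
\[U'=(U\times\R)\cup(Y\times\{|t|>T\})\]
form a cofinal family of neighborhoods of infinity in $V'$. By van Kampen's theorem, $\pi_1U'$ is the pushout of two copies of the surjection $\pi_1U\to\pi_1Y$. So $\pi_1U'\to\pi_1V'$ is an isomorphism.

Given a neighborhood of infinity $V_0\subset V$, choose $U'$ inside its preimage. Then choose a neighborhood of infinity $V_1\subset V$ whose preimage lies in $U'$. Suppose a loop in $V_1$ bounds a disc in $V$. Lift the disc to $V'$. Its boundary lies in $U'$, so it also bounds there, and the original loop bounds in $V_0$. Combined with Lemma \ref{Lem:Ends} for $V$, this shows that $V$ has one end, whose system of fundamental groups is pro-isomorphic to $\pi_1V$.

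\textbf{Step 3: the collar.} By general position, the homotopy equivalence $B\to V$ is homotopic to an embedding. Let $\nu$ be its normal bundle, and let $V^\circ$ be the complement of an open tubular neighborhood. As $\nu$ has rank at least three, $\partial V^\circ$, $V^\circ$ and $V$ have the same fundamental group. Excision in the universal covers shows that $\partial V^\circ\hookrightarrow V^\circ$ is a homotopy equivalence. By \ref{T:Sieb}, $V^\circ\cong\partial V^\circ\times[0,\infty)$. So $V$ is diffeomorphic to the total space of $\nu$.

Finally, $\mathrm TB\oplus\nu$ is associated, by the isotropy representation, to a $K$-reduction of the flat $G$-bundle of $\rho$. Since the rank of $\nu$ exceeds $\dim B$, this determines $\nu$. The topological type of that $G$-bundle is locally constant in $\rho$.
\end{proof}

\section{Knotted Einstein Structures}

In this section, $G=\SO_0(p,p+1)$ with $p\geq3$. We prove Theorem \ref{Thm:Approx} in three steps.
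\begin{enumerate}[noitemsep,label=(\roman*)]
\item (Osculation) The curve $\xi$ bounds a disc that is asymptotically $\iota$-Fuchsian.
\item (Closing) A large part of this disc extends to a closed surface that is nearly $\iota$-Fuchsian elsewhere.
\item (Contraction) The holonomy is $p$-Anosov, and its limit map is close to $\xi$.
\end{enumerate}
We then deduce Theorem \ref{Thm:Knot}.

\subsection{Osculating Circles}
Let $k=\lfloor p/2\rfloor$. Let $\iota:\SL(2,\R)\to G$ be the action on $\R^{p,p+1}=E_0\oplus(\R^2\otimes\R^{2k})$. Here the second summand carries the tensor product of two symplectic forms, and $E_0$ is the adjoint representation $\R^{1,2}$ for $p$ odd and the trivial representation $\R^{0,1}$ for $p$ even. This is the representation $\iota_0$ of \cite{DE25}. Its centralizer in $\g$ is the Lie algebra of $\Sp(2k,\R)$.

Fix a Euclidean norm on $\R^{p,p+1}$ for which $\iota(\SO(2))$ is orthogonal and $\iota(a_t)$ is symmetric, where $a_t=\mathrm{diag}(e^{t/2},e^{-t/2})$. Write $\iota(a_t)=\exp(tH)$. The eigenvalues of $H$ lie in $\{0,\pm\frac12,\pm1\}$. Let $T_+,T_-\in\Iso_p$ be the sums of the positive and of the negative eigenspaces.

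Let $o\in\Ha^2$ be the fixed point of $\SO(2)$, and let $\infty\in\partial\Ha^2=\sph^1$ be the attracting point of $a_t$. The limit curve of $\iota$ is given by $c(h\infty)=\iota(h)T_+$. If $Y\in\g$ preserves $T_+$, it also preserves $T_+^\perp$, so it lowers the eigenvalues of $H$ by at most $\frac12$. Hence
\begin{equation}\label{Eq:Levi}
\|\Ad(\iota(a_t)^{-1})Y\|\leq e^{t/2}\|Y\|\qquad(t\geq0).
\end{equation}

\begin{lemma}[Osculation]\label{Lem:Osc}
Let $\xi:\sph^1\to\Iso_p$ have everywhere generic velocity. After conjugating $\iota$ in $\SO(p,p+1)$ if necessary, there is a smooth map $g:\sph^1\to G$ such that $\xi(x)=g(x)c(x)$ and $g^{-1}g'(x)$ preserves $c(x)$ for all $x$.
\end{lemma}

\begin{proof}
Write tangent vectors at $T=T_+$ as pairs $(\omega,u)\in\Lambda^2T^*\oplus T^*$, where $\omega$ is the skew form and $u$ is the component along $T^\perp/T$. The stabilizer of $T$ in $G$ is the semidirect product of $\GL^+(T)$, which acts naturally, and a connected unipotent group, which acts by the maps $(\omega,u)\mapsto(\omega,u+\omega(v,\cdot))$ for $v\in T$. A pair is generic when $\omega$ has rank $2k$ and $u$ is injective on $\ker\omega$.

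The generic vectors therefore form two $G$-orbits, which are exchanged by $\SO(p,p+1)$. The stabilizer of a generic vector is an extension of $\Sp(2k,\R)$ by a connected unipotent group, so it is connected. The velocity of $c$ is generic, as one sees by applying the lowering operator of $\mathfrak{sl}_2$ to $T_+$. We may thus assume that the velocities of $c$ and $\xi$ lie in the same orbit.

The set $\{(x,g)\mid g\cdot c'(x)=\xi'(x)\}$ is then a bundle over $\sph^1$ with connected fiber. Let $g$ be a smooth section. Differentiating $\xi=gc$ shows that $g^{-1}g'(x)$ preserves $c(x)$.
\end{proof}

For a smooth map $\psi$ from an open subset of $\Ha^2$ to $G$, define its \emph{defect} at $z=ho$ to be the norm of
\[\Ad(\iota(h)^{-1})\circ\psi^{-1}d\psi:\mathrm T_z\Ha^2\to\g .\]
For $z\neq o$, let $x(z)\in\sph^1$ be the endpoint of the ray from $o$ through $z$. Put $\psi_\infty(z)=g(x(z))$ and $\psi_\infty(o)=1$. At distance $s$ from $o$ we have $|dx|=1/\sinh s$. By Lemma \ref{Lem:Osc} and \eqref{Eq:Levi},
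\begin{equation}\label{Eq:Defect}
\text{the defect of $\psi_\infty$ is $O(e^{-s/2})$ at distance $s\geq1$ from $o$.}
\end{equation}

\subsection{Closing Up the Surface}
Let $j$ be a lift to $\SL(2,\R)$ of the holonomy of a hyperbolic surface. We consider maps $\psi$ from its universal cover to $G$ that satisfy
\begin{equation}\label{Eq:Equiv}
\psi(j(\gamma)z)=\rho(\gamma)\,\psi(z)\,\iota(j(\gamma))^{-1}
\end{equation}
for some representation $\rho$. The form $A=\psi^{-1}d\psi$ descends to the surface, with values in the adjoint bundle of $\iota\circ j$. It satisfies the Maurer--Cartan equation, and its norm is the defect of $\psi$. We call such forms \emph{flat}. Conversely, every flat form integrates to a pair $(\psi,\rho)$.

Fix a hyperbolic surface $\Sigma$ of genus two with one geodesic boundary component of length $2$. Let $\Sigma^+$ be $\Sigma$ with the standard half-collar attached to its boundary.

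\begin{lemma}[Absorbing Holonomy]\label{Lem:Cap}
For every $\varepsilon>0$ there is $\delta>0$ with the following property. Every flat form of norm at most $\delta$ on the half-collar agrees, on the outer half of that collar, with a flat form of norm at most $\varepsilon$ on $\Sigma^+$.
\end{lemma}

\begin{proof}
There are finitely many lifts $j$, so we may fix one. Let $\rho_0=\iota\circ j$. Choose free generators of $\pi_1\Sigma$ for which the boundary is $\partial=[\alpha_1,\beta_1][\alpha_2,\beta_2]$. Since $\Sp(2k,\R)$ is semisimple, it contains elements $z_1,z_2$ arbitrarily close to $1$ that fix no common nonzero vector in its Lie algebra. Define
\[\rho_1(\alpha_i)=z_i\rho_0(\alpha_i),\qquad\rho_1(\beta_i)=\rho_0(\beta_i).\]
Then $\rho_1(\partial)=\rho_0(\partial)$. The elements $j(\beta_1),j(\beta_2)$ generate a Zariski dense subgroup of $\SL(2,\R)$. So a vector of $\g$ fixed by $\rho_1$ lies in $\mathfrak{sp}(2k,\R)$, and is therefore zero. By \cite[\S3.7]{Gol84}, the map $\rho\mapsto\rho(\partial)$ is a submersion at $\rho_1$. Consequently, the image of every neighborhood of $\rho_0$ is a neighborhood of $\rho_0(\partial)$.

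Now integrate the given form on the universal cover of the collar, obtaining a map $\psi$ equal to $1$ at a base point. For small $\delta$, this map is $C^1$-close to $1$ on a fundamental domain, and its holonomy is close to $\rho_0(\partial)$. Choose $\rho$ close to $\rho_0$ with this boundary value. A partition of unity gives a map $\psi'$ on the universal cover of $\Sigma^+$ that satisfies \eqref{Eq:Equiv} and is $C^1$-close to $1$ on a fundamental domain.

Over the collar, $\psi=\psi'\exp\zeta$ for a $C^1$-small section $\zeta$ of the adjoint bundle. Let $\chi$ be a cutoff function equal to $0$ near $\Sigma$ and to $1$ on the outer half of the collar. The map $\psi'\exp(\chi\zeta)$ gives the required form.
\end{proof}

\begin{proposition}[Closing]\label{Prop:Closing}
For large $N$, there are closed hyperbolic surfaces $S_N$ with lifted holonomies $j_N$, and pairs $(\psi_N,\rho_N)$ satisfying \eqref{Eq:Equiv}, with the following properties for some $R_N\to\infty$ and $\varepsilon_N\to0$.
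\begin{enumerate}[noitemsep,label=(\roman*)]
\item The ball $B(o,R_N)$ embeds in $S_N$, and $\psi_N=\psi_\infty$ on it.
\item The map $\psi_N$ is smooth off the orbit of $o$, and has defect at most $\varepsilon_N$ outside the translates of this ball.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Pi$ be the right-angled $2N$-gon centered at $o$ whose sides have lengths alternately $1$ and $b_N$, where $\sinh\frac12\sinh\frac{b_N}2=\cos\frac\pi N$. The numbers $b_N$ are bounded, and $\partial\Pi$ lies at distance $\log N+O(1)$ from $o$. Glue $\Pi$ to its mirror image along the sides of length $b_N$, which we call \emph{seams}. The result has $N$ geodesic boundary components of length $2$. Attach a copy of $\Sigma$ to each, and call the closed surface $S_N$.

On the $\frac13$-neighborhood of a seam, the function $x(z)$ varies by $O(1/N)$. Using a cutoff on each of these neighborhoods, modify $x$ to a map $\hat x$ that is constant near each seam. Where it has been modified, both $|d\hat x|$ and the distance from $\hat x$ to $x$ are $O(1/N)$. There, $z$ is within a bounded distance of the ray from $o$ to $\hat x(z)$. By \eqref{Eq:Levi}, the map $g\circ\hat x$ has defect $O(N^{-1/2})$ on these neighborhoods. Elsewhere in $\Pi$ it equals $\psi_\infty$.

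The flat form of $g\circ\hat x$ vanishes near the seams, so it extends by zero over the mirror polygon. By \eqref{Eq:Defect} it has norm $O(N^{-1/2})$ on the $N$ boundary collars. Lemma \ref{Lem:Cap} extends it over the copies of $\Sigma$, with norm tending to zero as $N\to\infty$. We obtain a flat form on $S_N\setminus\{o\}$. Its holonomy around $o$ is trivial, because $\psi_\infty$ is single valued. Integrating it gives $(\psi_N,\rho_N)$, with $R_N=\log N-O(1)$.
\end{proof}

\subsection{The Anosov Property}

\begin{proof}[Proof of Theorem \ref{Thm:Approx}]
For $h\in\SL(2,\R)$, put $\Psi(h)=\psi_N(ho)\iota(h)$. Then $\Psi(j_N(\gamma)h)=\rho_N(\gamma)\Psi(h)$. Along the geodesic $z_t=ha_to$, consider the cocycle
\[D(s,t)=\Psi(ha_s)^{-1}\Psi(ha_t).\]
Its infinitesimal generator at time $t$ differs from $H$ by at most the defect at $z_t$. Let $\U\subset\Gr_p(\R^{2p+1})$ be the set of graphs of linear maps $T_+\to T_-^\perp$ of norm at most one, with the metric given by the operator norm. All constants below are independent of $N$.

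\textbf{Step 1: away from the orbit of $o$.} The eigenvalues of $H$ are at least $\frac12$ on $T_+$ and at most $0$ on $T_-^\perp$. So the vector field of $H$ on $\U$ is linear and contracts at rate at least $\frac12$. Hence there is $\eta>0$ such that, if the defect is at most $\eta$ on $[s,t]$, then $D(s,t)$ maps $\U$ into itself with Lipschitz constant at most $e^{-(t-s)/4}$. By \eqref{Eq:Defect} and Proposition \ref{Prop:Closing}, there is $r$ such that, for large $N$, the defect is at most $\eta$ outside the translates of $B(o,r)$.

\textbf{Step 2: crossing $B(o,r)$.} Suppose $d(z_0,o)\leq r$, and let $y^\pm$ be the endpoints of the geodesic. For $r<\tau<R_N-r$ we have
\[D(-\tau,\tau)=\iota(a_\tau)\,m_\tau\,\iota(a_\tau),\qquad m_\tau=\iota(h)^{-1}g(x(z_{-\tau}))^{-1}g(x(z_\tau))\,\iota(h).\]
The right-hand side does not depend on $N$. As $\tau\to\infty$, the set $\iota(a_\tau)\U$ shrinks to $T_+$, and $m_\tau$ converges to an element $m$ with
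\[mT_+=\iota(h)^{-1}g(y^-)^{-1}\xi(y^+),\qquad T_-=\iota(h)^{-1}g(y^-)^{-1}\xi(y^-).\]
Since $\xi$ is transverse, $mT_+$ is complementary to $T_-^\perp$. It is therefore attracted to $T_+$ by $\iota(a_\tau)$. All of this is uniform in $h$, which ranges over a compact set. So we may fix $\tau>r$ such that $D(-\tau,\tau)$ always maps $\U$ into itself, with Lipschitz constant at most some $C_1\geq1$.

\textbf{Step 3: the gap.} Take $N$ so large that $R_N>10\tau$. Let $\gamma\neq1$, and let $z_t=ha_to$, for $0\leq t\leq\ell$, be the segment from $o$ to $j_N(\gamma)o$. For each other orbit point within distance $r$ of this segment, mark the interval of length $2\tau$ centered at the time of closest approach. These intervals are disjoint and lie in $[R_N,\ell-R_N]$, and there are at most $\ell/R_N$ of them. Step 1 applies on the rest of $[\tau,\ell-\tau]$. Hence $D(\tau,\ell-\tau)$ maps $\U$ into itself with Lipschitz constant at most
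\[e^{\tau/2}\,(C_1e^{\tau/2})^{\ell/R_N}e^{-\ell/4}\leq e^{\tau/2}e^{-\ell/8},\]
for large $N$.

The derivative of an invertible matrix $D$ at a $p$-plane $L$ has norm $\|(D|_L)^{-1}\|\cdot\|D\bmod L\|$. By the min-max principle, this is at least $\sigma_{p+1}(D)/\sigma_p(D)$. Moreover, $\rho_N(\gamma)$ differs from $D(\tau,\ell-\tau)$ by bounded factors on both sides. So $\sigma_{p+1}/\sigma_p(\rho_N(\gamma))=O(e^{-\ell/8})$, and $\rho_N$ is $p$-Anosov.

\textbf{Step 4: the limit map.} In the same notation, $\rho_N(\gamma)=\Psi(ha_{\ell-\tau})\,b_\gamma$ with $b_\gamma$ bounded. Since $D(R_N,\ell-\tau)$ preserves $\U$,
\[\rho_N(\gamma)\,b_\gamma^{-1}\U\subset\Psi(ha_{R_N})\U=g(h\infty)\,\iota(h)\,\iota(a_{R_N})\U .\]
Let $\gamma\to y\in\sph^1$ along a sequence for which $b_\gamma$ and $h\in\SO(2)$ converge. The sets $b_\gamma^{-1}\U$ eventually contain a fixed open set. It follows that $\xi_{\rho_N}(y)\in g(y)\iota(h)\iota(a_{R_N})\U$, where now $h\infty=y$. As $N\to\infty$, this set shrinks to $g(y)c(y)=\xi(y)$, uniformly in $y$.
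\end{proof}

\subsection{Topology of the Quotient}

\begin{proof}[Proof of Theorem \ref{Thm:Knot}]
Let $\mathbf H$ denote the quaternions, and write $\R^{3,4}=\mathrm{Im}\,\mathbf H\oplus\mathbf H$ with the form $|v|^2-|w|^2$. Following \cite{ER25}, put
\[T_q=\{(v,qv)\mid v\in\mathrm{Im}\,\mathbf H\}\in\Iso_3,\qquad q\in\sph^3 .\]
The inner product of $(v,qv)$ and $(v,q'v)$ is $|v|^2(1-\langle q,q'\rangle)$. So $T_q$ and $T_{q'}$ are transverse for $q\neq q'$.

At $q=1$, the derivative of $q\mapsto T_q$ in a unit direction $u$ is $v\mapsto(0,uv)$. Its skew form is $-\langle u\times\cdot,\cdot\rangle$, which has kernel $\R u$, and it sends $u$ to $(0,-1)\notin T_1$. So it is generic. By left translation, every nonzero tangent vector to this sphere is generic. Theorem \ref{Thm:Approx} therefore applies to $\xi(y)=T_{\kappa(y)}$. We take $\rho=\rho_N$ and $S=S_N$ for a large $N$.

\textbf{Step 1: a retraction.} Identify the double cover of $\Ein^{2,3}$ with $\sph^3\times\sph^2$ by $(q,v)\mapsto(v,qv)$. Let $\widehat\Omega$ and $\widehat\Lambda$ be the preimages of $\Omega_\rho$ and $\Lambda_\rho$. Let $U$ be a closed tubular neighborhood of $\kappa$, and let $E$ be the closure of $\sph^3\setminus U$.

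The plane $\xi_\rho(y)$ is the graph of an isometric embedding $A_y:\mathrm{Im}\,\mathbf H\to\mathbf H$ close to left multiplication by $\kappa(y)$. So $\widehat\Lambda$ is the image of the embedding
\[\sph^1\times\sph^2\to\sph^3\times\sph^2,\qquad(y,v)\mapsto\big((A_yv)v^{-1},v\big),\]
which is uniformly close to $\kappa\times\mathrm{id}$. For large $N$, the set $\widehat\Lambda$ lies in the interior of $U\times\sph^2$, and its inclusion there is a homotopy equivalence. Put $Y=(U\times\sph^2)\setminus\widehat\Lambda$. Lefschetz duality gives
\[H_i(Y,\partial U\times\sph^2)\cong\check H^{5-i}(U\times\sph^2,\widehat\Lambda)=0\quad\text{for all }i .\]
The torus $\partial U$ is a $K(\Z^2,1)$, so the projection $\partial U\times\sph^2\to\partial U$ extends over $Y$. Together with the projection to $\sph^2$, this gives a retraction
\[\widehat\Omega=(E\times\sph^2)\cup Y\longrightarrow E\times\sph^2 .\]
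This proves (i). By excision, the inclusion of $E\times\sph^2$ in $\widehat\Omega$ is also a homology isomorphism. Thus $\Omega_\rho$ is connected and $b_1(\Omega_\rho)\leq1$.

\textbf{Step 2: no three-dimensional fiber.} Since $\kappa$ is nontrivial, $E$ is aspherical and $\partial U$ is incompressible. So $E$ has a cover homotopy equivalent to a torus. Pulling it back by the retraction gives a connected cover $\Omega^*$ of $\Omega_\rho$ with $H_4(\Omega^*;\Q)\neq0$. By transfer, every finite cover of $\Omega^*$ has the same property. Hence no finite cover of $\Omega_\rho$ is homotopy equivalent to a complex of dimension three.

If $M_\rho$ virtually fibered, then pulling the bundle back to $\Ha^2$ would give a finite cover of $\Omega_\rho$ homotopy equivalent to the fiber, which is a closed $3$-manifold. So $M_\rho$ does not virtually fiber.

Finally, suppose $f:M_\rho\to S$ is any fiber bundle projection. Then $f_*(\pi_1M_\rho)$ has finite index in $\pi_1S$. Its normal subgroup $f_*(\pi_1\Omega_\rho)$ has $b_1\leq1$. A subgroup of $\pi_1S$ with $b_1\leq1$ is cyclic, and a cyclic normal subgroup of a hyperbolic surface group is trivial. So $f_*$ factors through an endomorphism of $\pi_1S$ whose image has finite index. Comparing first Betti numbers shows that this endomorphism is onto, and it is then an isomorphism because surface groups are Hopfian. The pullback of $f$ to $\Ha^2$ is therefore $\Omega_\rho$, which is again homotopy equivalent to a closed $3$-manifold. This contradiction proves (ii).
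\end{proof}

\begin{thebibliography}{AMTW25}
\bibitem[ADL24]{ADL24} D. Alessandrini, C. Davalo, Q. Li, \emph{Projective structures with (quasi-)Hitchin holonomy}, J. Lond. Math. Soc. 110 (2024).
\bibitem[AMTW25]{AMTW25} D. Alessandrini, S. Maloni, N. Tholozan, A. Wienhard, \emph{Fiber bundles associated with Anosov representations}, Forum Math. Sigma 13 (2025); arXiv:2303.10786.
\bibitem[BPS19]{BPS19} J. Bochi, R. Potrie, A. Sambarino, \emph{Anosov representations and dominated splittings}, J. Eur. Math. Soc. 21 (2019).
\bibitem[BL66]{BL66} W. Browder, J. Levine, \emph{Fibering manifolds over a circle}, Comment. Math. Helv. 40 (1966).
\bibitem[Cap76]{Cap76} S. Cappell, \emph{A splitting theorem for manifolds}, Invent. Math. 33 (1976).
\bibitem[Cas67]{Cas67} A. Casson, \emph{Fibrations over spheres}, Topology 6 (1967).
\bibitem[Cer70]{Cer70} J. Cerf, \emph{La stratification naturelle des espaces de fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie}, Publ. Math. IH\'ES 39 (1970).
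\bibitem[CTT19]{CTT19} B. Collier, N. Tholozan, J. Toulisse, \emph{The geometry of maximal representations of surface groups into $\SO_0(2,n)$}, Duke Math. J. 168 (2019).
\bibitem[Dav25]{Dav25} C. Davalo, \emph{Nearly geodesic immersions and domains of discontinuity}, Geom. Topol. 29 (2025).
\bibitem[DE25]{DE25} C. Davalo, P. Evans, \emph{On Einstein structures for $\SO_0(p,p+1)$-surface group representations}, arXiv:2510.12779.
\bibitem[DV09]{DV09} R. Daverman, G. Venema, \emph{Embeddings in Manifolds}, Amer. Math. Soc., 2009.
\bibitem[DS20]{DS20} D. Dumas, A. Sanders, \emph{Geometry of compact complex manifolds associated to generalized quasi-Fuchsian representations}, Geom. Topol. 24 (2020).
\bibitem[ER25]{ER25} P. Evans, J. M. Riestenberg, \emph{Transverse spheres in flag manifolds}, arXiv:2507.19306.
\bibitem[Gol84]{Gol84} W. Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. 54 (1984).
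\bibitem[Got79]{Got79} D. Gottlieb, \emph{Poincar\'e duality and fibrations}, Proc. Amer. Math. Soc. 76 (1979).
\bibitem[GLT88]{GLT88} M. Gromov, H. B. Lawson, W. Thurston, \emph{Hyperbolic 4-manifolds and conformally flat 3-manifolds}, Publ. Math. IH\'ES 68 (1988).
\bibitem[GKW15]{GKW15} O. Guichard, F. Kassel, A. Wienhard, \emph{Tameness of Riemannian locally symmetric spaces arising from Anosov representations}, arXiv:1508.04759.
\bibitem[GW12]{GW12} O. Guichard, A. Wienhard, \emph{Anosov representations: domains of discontinuity and applications}, Invent. Math. 190 (2012).
\bibitem[Har26]{Har26} M. Hart, \emph{Topology of domains of discontinuity for Anosov representations via circle actions}, arXiv:2601.07705.
\bibitem[HR04]{HR04} J.-C. Hausmann, E. Rodriguez, \emph{The space of clouds in Euclidean space}, Experiment. Math. 13 (2004).
\bibitem[HW41]{HW41} W. Hurewicz, H. Wallman, \emph{Dimension Theory}, Princeton Univ. Press, 1941.
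\bibitem[KL18]{KL18} M. Kapovich, B. Leeb, \emph{Finsler bordifications of symmetric and certain locally symmetric spaces}, Geom. Topol. 22 (2018).
\bibitem[KLP17]{KLP17} M. Kapovich, B. Leeb, J. Porti, \emph{Anosov subgroups: dynamical and geometric characterizations}, Eur. J. Math. 3 (2017).
\bibitem[KLP18]{KLP18} M. Kapovich, B. Leeb, J. Porti, \emph{Dynamics on flag manifolds: domains of proper discontinuity and cocompactness}, Geom. Topol. 22 (2018).
\bibitem[KN26]{KN26} F. Kassel, A. Nolte, \emph{Topological aspects of Anosov representations}, arXiv:2612.51195.
\bibitem[Kle55]{Kle55} V. Klee, \emph{Some topological properties of convex sets}, Trans. Amer. Math. Soc. 78 (1955).
\bibitem[Lab06]{Lab06} F. Labourie, \emph{Anosov flows, surface groups and curves in projective space}, Invent. Math. 165 (2006).
\bibitem[Sie69]{Sie69} L. Siebenmann, \emph{On detecting open collars}, Trans. Amer. Math. Soc. 142 (1969).
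\bibitem[Sta62]{Sta62} J. Stallings, \emph{The piecewise-linear structure of Euclidean space}, Proc. Cambridge Philos. Soc. 58 (1962).
\bibitem[Wal78]{Wal78} F. Waldhausen, \emph{Algebraic $K$-theory of generalized free products}, Ann. of Math. 108 (1978).
\end{thebibliography}

\end{document}
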